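# When does Fourier restriction hold pointwise?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all exponents for which a restriction estimate $L^p(\mathbb R^d)\to L^q(\mu)$ forces $\mu$-almost every point to be a Lebesgue point of $\hat f$, for every $f\in L^p$. This happens if and only if $q>p$ or $p'$ is an even integer. When $q>p$ we bound the strong $r$-maximal function of $\hat f$ in the optimal range $r<p'$. This answers questions of Müller–Ricci–Wright, Ramos, Bilz and Bulj–Kovač, and it determines the threshold for $r$ in Jesurum's theorem on the moment curve.

## 1. Introduction

Write $e(x)=e^{2\pi ix}$ and $\hat f(\xi)=\int f(x)e(-x\cdot\xi)\,dx$. Let $1<p\le2$ and $1\le q<\infty$. A positive Borel measure $\mu$ on $\mathbb R^d$ *satisfies* $\mathrm R(p,q)$ if
$$\|\hat f\|_{L^q(\mu)}\le A\|f\|_p\qquad(f\in L^1\cap L^p).$$
Then $\mu$ is locally finite, and $f\mapsto\hat f$ extends to an operator $\mathcal R:L^p\to L^q(\mu)$.

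Müller, Ricci and Wright [MRW] asked whether $\mathcal Rf$ is a pointwise restriction of the function $\hat f\in L^{p'}(\mathbb R^d)$. We say that $\mu$ *satisfies* $\mathrm L(p)$ if, for every $f\in L^p$, $\mu$-almost every $\xi$ is a Lebesgue point of $\hat f$ with value $\mathcal Rf(\xi)$.

A *box* is an axis-parallel rectangle. Put
$$\langle h\rangle_{r,R}=\Big(\frac1{|R|}\int_R|h|^r\Big)^{1/r},\qquad M_rh(\xi)=\sup_{t>0}\langle h\rangle_{r,B(\xi,t)},\qquad \mathcal M_rh(\xi)=\sup_{\text{boxes }R\ni\xi}\langle h\rangle_{r,R}.$$
Clearly $M_r\lesssim\mathcal M_r$.

### Previous results

* **Planar curves and spheres.** After [MRW] and Vitturi [V], Ramos [R1] proved $\mathrm L(p)$ for the circle when $p<4/3$, and for higher-dimensional spheres when $p\le4/3$. Fraccaroli [F] treated convex curves. Ramos [R2] bounded $M_r\hat f$ on the circle for $r\le2$ and asked about $2<r\le4$.
* **The moment curve.** For $d\ge3$, Jesurum [J] bounded $M_r\hat f$ in Drury's range of $p$. He needed $r\le p'/d$ when $p'\ge d(d+2)/2$, and $r<p'-(d^2+d-2)/2$ otherwise. He showed that $r\le p'$ is necessary.
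* **General measures.** For $q>p$, Kovač [K] showed that $\mathrm R(p,q)$ implies a maximal inequality with the absolute value *outside* the average. He deduced $\mathrm L(2p/(p+1))$, an exponent that never exceeds $4/3$. Bulj and Kovač [BK] proved a multiparameter version.

Problems 2 and 3 of [BK] ask whether $\mathrm R(p,q)$ with $q>p$ implies convergence of averages over axis-parallel ellipsoids, and whether it implies $\mathrm L(p)$. Bilz [B] also records the question whether $q>p$ is needed.

### New results

**Theorem 1.** Let $1<p<2$, $p<q<\infty$ and $1\le r<p'$. If $\mu$ satisfies $\mathrm R(p,q)$, then for every $f\in L^p$
$$\|\mathcal M_r\hat f\|_{L^q(\mu)}\le C_{d,p,q,r}\,A\|f\|_p .$$
Moreover, for $\mu$-almost every $\xi$, $\langle\hat f-\mathcal Rf(\xi)\rangle_{r,R}\to0$ as the diameter of the box $R\ni\xi$ tends to $0$.

This solves both problems of [BK], since an axis-parallel ellipsoid fills a fixed proportion of its circumscribed box.

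**Theorem 2.** Let $d\ge1$ and $1<p<2$, with $p'$ not an even integer. There are a compactly supported probability measure $\mu$ satisfying $\mathrm R(p,p)$ and a function $f\in L^p(\mathbb R^d)$ such that
$$\limsup_{t\to0}\Big|\frac1{|B(\xi,t)|}\int_{B(\xi,t)}\hat f\,\Big|=\infty\qquad\text{for $\mu$-almost every }\xi .$$

**Theorem 3.** Let $d\ge1$, $1<p\le2$ and $1\le q<\infty$. The implication $\mathrm R(p,q)\Rightarrow\mathrm L(p)$ holds for all measures on $\mathbb R^d$ if and only if $q>p$ or $p'$ is an even integer.

The range of $r$ in Theorem 1 is optimal. Testing on a bump $\hat f=\varphi(\cdot/t)$ with $t\to0$ rules out $r>p'$ for every $\mu\ne0$, as in [R2, J]. The case $r=p'$ fails for Lebesgue measure and $q=p'$. There is, however, a weak-type endpoint.

**Theorem 4.** Suppose that $\mu$ satisfies $\mathrm R(p_0,q_0)$, with $p_0<2$ and $p_0<q_0$. If $1<p<p_0$ and $q/p'=q_0/p_0'$, then
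$$\|M_{p'}\hat f\|_{L^{q,\infty}(\mu)}\lesssim\|f\|_p .$$

### Two applications

*The moment curve.* Drury [D] proved $\mathrm R(p,q)$ for the measure $dt$ on the moment curve when $1<p<\frac{d^2+d+2}{d^2+d}$ and $q=\frac{2p'}{d(d+1)}$. Here $q>p$. So Jesurum's estimate holds for **all $r<p'$**, even for $\mathcal M_r$. At $r=p'$ we obtain weak type for $M_{p'}$; we do not decide strong type there. On the circle, Theorem 1 answers Ramos's question affirmatively.

*Spheres.* Theorem 1 and the Stein–Tomas theorem give $\mathrm L(p)$ on $S^{d-1}$ for $p\le\frac{2(d+1)}{d+3}$. This passes $4/3$ in every dimension $d\ge4$. Combined with the recently announced proof of the restriction conjecture ([O]; see also [C]), Theorem 1 gives $\mathrm L(p)$ in the whole range $p<\frac{2d}{d+1}$. None of our four theorems depends on [O] or [C].

## 2. Proof of Theorem 1

The key observation is that positive averages of $\hat f$ near $\xi$ are controlled by a variation norm of the partial Fourier integrals *at the single point* $\xi$. For $f\in L^1$ define
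$$Sf(\xi)=\sup_{\text{boxes }Q}|\widehat{f1_Q}(\xi)|,\qquad V_tf(\xi)=\sup\Big(\sum_{I_1\in\mathcal I_1,\dots,I_d\in\mathcal I_d}\big|\widehat{f1_{I_1\times\dots\times I_d}}(\xi)\big|^t\Big)^{1/t}.$$
Here each $\mathcal I_j$ ranges over finite families of disjoint intervals. If a box $R$ has side lengths $\ell_j$, let $\mathcal D_R$ be the grid of boxes $\prod_j[n_j/\ell_j,(n_j+1)/\ell_j)$, $n\in\mathbb Z^d$.

**Lemma 2.1.** Let $f\in L^1$, $2\le r\le\infty$, $t=r'$ and $\xi\in R$. Then
$$\langle\hat f\rangle_{r,R}\le(4\pi)^d\min\Big\{V_tf(\xi),\ \Big(\sum_{Q\in\mathcal D_R}S(f1_Q)(\xi)^t\Big)^{1/t}\Big\}.$$

*Proof.* By modulation and dilation, assume that $\xi=0$ and that $R\subset[-1,1]^d$ is a unit cube. Let $\lambda=\delta_0+du$ on $[0,1)$. For $0\le y<1$ and $|\eta|\le1$,
$$e(-y\eta)=\int1_{\{u\le y\}}\,w(u,\eta)\,d\lambda(u),$$
where $w(0,\eta)=1$ and $w(u,\eta)=-2\pi i\eta\,e(-u\eta)$ for $u>0$. In particular $|w|\le2\pi$.

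Write $x=n+y$ with $n\in\mathbb Z^d$ and $y\in[0,1)^d$, and use this identity in each coordinate. For $\eta\in R$ we get
$$|\hat f(\eta)|\le(2\pi)^d\int\Big|\sum_ne(-n\cdot\eta)\int_{n+\prod_j[u_j,1)}f\,\Big|\,d\lambda^{\otimes d}(u).$$
Take the $L^r(R)$ norm, and apply Minkowski's inequality and the Hausdorff–Young inequality for Fourier series. For fixed $u$, the boxes $n+\prod_j[u_j,1)$ form a product family with one member in each grid cube. Both bounds follow, since $\lambda$ has mass $2$. ∎

The next lemma is a sublinear form of the variational Christ–Kiselev lemma [CK; OSTTW, Appendix B]. The idea of iterating Christ–Kiselev in the coordinates comes from [BK].

Call $T$ *admissible with constant $A$* if it assigns to each $f\in L^1\cap L^p$ a lower semicontinuous function $Tf\ge0$ such that:

* each map $f\mapsto Tf(\xi)$ is a seminorm bounded by $\|f\|_1$;
* $\|Tf\|_{L^q(\mu)}\le A\|f\|_p$.

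**Lemma 2.2.** Let $p<t\le q$ and $1\le j\le d$. If $T$ is admissible with constant $A$, then
$$T^{(j)}f=\sup_{\mathcal I}\Big(\sum_{I\in\mathcal I}T(f1_{\{x_j\in I\}})^t\Big)^{1/t}$$
is admissible with constant $C_{p,t}A$. Here $\mathcal I$ ranges over finite families of disjoint intervals.

*Proof.* Only the $L^q$ bound needs proof. Let $\|f\|_p=1$ and $\phi(a)=\int_{x_j\le a}|f|^p$. For $0\le i<2^m$, let $f_{m,i}$ be the part of $f$ on which $\phi(x_j)\in[i2^{-m},(i+1)2^{-m})$. Then $\|f_{m,i}\|_p^p=2^{-m}$. Since $t\le q$, Minkowski's inequality gives
$$\Big\|\Big(\sum_i(Tf_{m,i})^t\Big)^{1/t}\Big\|_{L^q(\mu)}\le A\,2^{m(1/t-1/p)}.\tag{2.1}$$

Up to endpoints, every subinterval of $[0,1]$ is a disjoint union of dyadic intervals, with at most two of each length. So $f1_{\{x_j\in I\}}$ is an $L^1$-convergent sum of pieces $f_{m,i}$, with at most two for each $m$. Disjoint intervals $I$ use different pieces. Hence
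$$T^{(j)}f\le2\sum_{m\ge0}\Big(\sum_i(Tf_{m,i})^t\Big)^{1/t},$$
and (2.1) is summable because $t>p$. ∎

*Proof of Theorem 1.* By increasing $r$ within $[1,p')$, we may assume that $t=r'$ satisfies $p<t\le\min(2,q)$. Start from $Tf=|\hat f|$ and apply Lemma 2.2 for $j=1,\dots,d$. The resulting operator dominates $V_t$, so
$$\|Sf\|_{L^q(\mu)}\le\|V_tf\|_{L^q(\mu)}\lesssim A\|f\|_p.\tag{2.2}$$
Lemma 2.1 now gives the maximal inequality for $f\in L^1\cap L^p$.

If $f_n\to f$ in $L^p$, then $\hat f_n\to\hat f$ in $L^{p'}$. Hence $\mathcal M_r\hat f\le\liminf\mathcal M_r\hat f_n$ everywhere, and Fatou's lemma extends the inequality to $L^p$.

Finally, for every Schwartz function $g$,
$$\limsup_{R\to\xi}\ \langle\hat f-\mathcal Rf(\xi)\rangle_{r,R}\le\mathcal M_r(\hat f-\hat g)(\xi)+|\mathcal R(f-g)(\xi)|.$$
The right side can be made arbitrarily small in $L^q(\mu)$. ∎

## 3. Even exponents and the endpoint

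The following proposition is the general form of an argument of Vitturi [V] and Ramos [R1].

**Proposition 3.1.** If $p'=2m$ with $m\in\mathbb N$, then $\mathrm R(p,q)$ implies $\|\mathcal M_1\hat f\|_{L^q(\mu)}\lesssim A\|f\|_p$, and hence $\mathrm L(p)$.

*Proof.* Let $f$ be Schwartz. Choose measurably $a_\xi=|R_\xi|^{-1}1_{R_\xi}$, with $R_\xi\ni0$ a rational box, so that $\mathcal M_1\hat f(\xi)\le2\int|\hat f(\xi+\eta)|a_\xi(\eta)\,d\eta$. For bounded, compactly supported $h\ge0$, put
$$H(y)=\int h(\xi)a_\xi(y-\xi)\,d\mu(\xi).$$

Plancherel's theorem and the dual restriction estimate give $\|(h\mu)^{*m}\|_2\le(A\|h\|_{q'})^m$. The operator $\mathcal M_1$ is bounded on $L^2$. So for $W\ge0$, with $\mathcal M_1^m$ denoting its $m$-th iterate,
$$\int W\,H^{*m}\le\int\mathcal M_1^mW\;d(h\mu)^{*m}\lesssim\|W\|_2\,(A\|h\|_{q'})^m.$$
Let $\tilde H=H\,\overline{\operatorname{sgn}\hat f}$. Then $|\tilde H^{*m}|\le H^{*m}$, and
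$$\int h\,\mathcal M_1\hat f\,d\mu\le2\int\hat f\,\tilde H\le2\|f\|_p\|\tilde H^{*m}\|_2^{1/m}\lesssim A\|f\|_p\|h\|_{q'}.$$
Conclude by duality and the density argument of §2. ∎

Theorem 3 follows from Theorem 1, Proposition 3.1 and Theorem 2. Indeed, for a probability measure $\mathrm R(p,p)$ implies $\mathrm R(p,q)$ for all $q\le p$.

*Proof of Theorem 4.* Put $c=q_0/p_0'$. Testing on bumps gives $\mu(B(\xi,\rho))\lesssim\rho^{dc}$. If $c>1$, then $\mu=0$. If $c=1$, then $\mu$ has bounded density, and the Hardy–Littlewood and Hausdorff–Young inequalities suffice. So assume $c<1$.

Let $M$ be the maximal operator over centered cubes with dyadic side lengths, and put
$$\mathcal C(E)=\sup_{0<\tau<1}\tau^c\mu\{M1_E>\tau\}.$$
By density and translation, we may take $f$ bounded and supported in a dyadic cube $Q_0$. We first prove that
$$\mathcal C(\{|\hat f|>\lambda\})\lesssim(\|f\|_{p_0}/\lambda)^{q_0}.\tag{3.1}$$

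Interlacing binary digits identifies $Q_0$ with an interval, in such a way that dyadic subcubes become subintervals. Using this ordering in place of $x_j$, split $f$ into pieces $f_{m,i}$ of equal $L^{p_0}$ mass, as in Lemma 2.2. Fix $p_0<t<\min(2,q_0)$ and $r=t'$, and put $a_m=(\sum_i(Sf_{m,i})^t)^{1/t}$. By (2.2) and the proof of (2.1), the function
$$b=\sum_{2^m\le1/\tau}2^{m/r}a_m+\tau^{-1/r}\sum_{2^m>1/\tau}a_m$$
satisfies $\|b\|_{L^{q_0}(\mu)}\lesssim\tau^{-1/p_0'}\|f\|_{p_0}$.

Fix a cube $R$ of dyadic side length centered at $\xi$. Decompose each $f1_Q$, $Q\in\mathcal D_R$, into pieces $f_{m,i}$, with at most two for each $m$. Let $f^{(m)}$ be the sum of all the pieces of generation $m$ that are used. Lemma 2.1, with exponents $\infty$ and $r$, gives
$$\sup_R|\widehat{f^{(m)}}|\lesssim2^{m/r}a_m(\xi),\qquad\langle\widehat{f^{(m)}}\rangle_{r,R}\lesssim a_m(\xi).$$
By Chebyshev's inequality, $|\hat f|\le Cb(\xi)$ on $R$ outside a set of measure at most $\tau|R|$. Thus $\{M1_{\{|\hat f|>\lambda\}}>\tau\}\subset\{Cb>\lambda\}$, which proves (3.1).

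Now let $\|f\|_p=1$ and $E_j=\{|\hat f|>2^j\}$, and define $\lambda_j$ by $\lambda_j^{1-p}=2^{j-1}$. Then $\int_{|f|>\lambda_j}|f|\le2^{j-1}$. Applying (3.1) to $f1_{\{|f|\le\lambda_j\}}$ and using $q_0>p_0$, we get
$$\sum_j2^{jq}\mathcal C(E_j)\lesssim\Big(\sum_j\lambda_j^{p-p_0}\int_{|f|\le\lambda_j}|f|^{p_0}\Big)^{q_0/p_0}\lesssim1.$$
For $0<c<1$ one has $\|\sum g_j\|_{L^{c,\infty}}^c\le C_c\sum\|g_j\|_{L^{c,\infty}}^c$ [STW]. Apply this to $M(|\hat f|^{p'})\lesssim\sum_j2^{jp'}M1_{E_j}$, and recall that $cp'=q$. ∎

## 4. Near-extremizers with prescribed correlations

The rest of the paper proves Theorem 2. From now on $s=p'>2$ is not an even integer.

The matrix $(1/(j-k))$ is bounded on $\ell^p$, while its triangular part is not. This is the classical source of Menshov-type divergence. We will realize this matrix inside a restriction operator. For that we need many near-extremizers whose phases have almost no correlations beyond the unavoidable ones.

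We obtain them from a sign change in the Fourier coefficients of $|1+e^{ix}|^s$. A similar sign change underlies the counterexamples of Hardy–Littlewood and Boas to the majorant property.

A *system* consists of a torus $G$, with Haar probability measure, and a finite set $\Sigma$ of its characters, with uniform probability measure $\nu$. Its extension operator is
$$E:L^2(\nu)\to L^s(G),\qquad Ek=\int k(\sigma)\,\sigma\,d\nu(\sigma).$$
For unimodular $u:\Sigma\to\mathbb C$, put
$$[u]=\|EuE^*\|_{p\to s}=\sup_{\|f\|_p,\|g\|_p\le1}|\langle uE^*f,E^*g\rangle|.$$
Then $[\bar u]=[u]\le\|E\|^2$. By Minkowski's inequality, $\|E\|$ and $[u]$ are multiplicative under tensor products of systems.

**Lemma 4.1.** For every $\varepsilon>0$ there are a system and unimodular functions $h,u$ such that
$$\|Eh\|_s\ge(1-\varepsilon)\|E\|,\qquad\|E(uh)\|_s\ge(1-\varepsilon)\|E\|,\qquad[u^2]\le\varepsilon\|E\|^2.$$

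*Proof.* **Step 1: a stable family of extremizers.** On $X=(\mathbb R/2\pi\mathbb Z)^n$ take $\Sigma=\{0,1\}^n$. Put
$$P_k(x)=2^{-n}\sum_\sigma k(\sigma)e^{i\sigma\cdot x},\qquad Z=\int_X|P_1|^s,\qquad\Psi(k)=Z^{-1}\int_X|P_k|^s.$$
Let $h_\theta(\sigma)=e^{i\sigma\cdot\theta}$ and $\mathcal N=\{\zeta h_\theta:|\zeta|=1,\ \theta\in X\}$. Note that $|P_{h_\theta}(x)|=\prod_j|\cos\frac{x_j+\theta_j}2|$. We claim that, for some $c=c(n,s)>0$,
$$\Psi(k)\le1-c\operatorname{dist}(k,\mathcal N)^2\qquad(\|k\|_2=1).\tag{4.1}$$

We have $|a+be^{ix}|^2=(|a|^2+|b|^2)(1+t\cos(x+\theta))$ with $0\le t\le1$, and $t=1$ exactly when $|a|=|b|$. The integral of $(1+t\cos x)^{s/2}$ is even and strictly convex in $t$. Therefore
$$\|a+be^{ix}\|_s\le c_s(|a|^2+|b|^2)^{1/2},$$
with equality exactly when $|a|=|b|$.

Write $P_k=\frac12(P_{k_0}+e^{ix_n}P_{k_1})$. Apply this inequality in $x_n$, then the triangle inequality in $L^{s/2}$, then induction on $n$. This gives $\Psi(k)\le1$. Equality forces $k_0$ and $k_1$ to be extremal with $|P_{k_0}|=|P_{k_1}|$ everywhere, and hence $k\in\mathcal N$.

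The function $\Psi$ is $C^2$. By compactness and symmetry, (4.1) follows if the Hessian on the unit sphere at $k=1$ is negative definite transversally to $\mathcal N$.

The functions $w_I(\sigma)=\prod_{j\in I}i(-1)^{\sigma_j}$, $I\subset\{1,\dots,n\}$, form an orthonormal basis, and $P_{w_I}/P_1=\prod_{j\in I}\tan(x_j/2)$. Under the probability density $|P_1|^s/Z$, these tangents are independent, with mean $0$ and variance $1/(s-1)$. So for $k=1+\sum_{I\ne\emptyset}a_Iw_I$,
$$\frac{\Psi(k)}{\|k\|_2^s}=1-\frac s2\sum_{I\neq\emptyset}\Big[\big(1-(s-1)^{1-|I|}\big)(\operatorname{Re}a_I)^2+\big(1-(s-1)^{-|I|}\big)(\operatorname{Im}a_I)^2\Big]+o(|a|^2).$$
The only null directions are real combinations of the $w_{\{j\}}$, and these are tangent to $\mathcal N$. This proves (4.1).

**Step 2: breaking the symmetry.** The Fourier coefficients of $|\cos(x/2)|^s$, normalized so that $b(0)=1$, are
$$b(m)=\frac{\Gamma(s/2+1)^2}{\Gamma(s/2+1+m)\,\Gamma(s/2+1-m)}.$$
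Since $s/2\notin\mathbb Z$, none of them vanishes, and $|b(m)|\sim\kappa|m|^{-s-1}$ with $\kappa>0$. With $\ell=\lceil s/2\rceil$ we have $b(1),b(\ell)>0>b(\ell+1)$. We can therefore choose $\tau_1,\tau_2,\tau_3>0$ such that
$$2b(1)b(\ell)\tau_1\tau_3=1,\qquad2b(1)^2\tau_2\tau_3=1,\qquad2b(1)^2b(\ell+1)\tau_1\tau_2=-1/\sqrt2.$$

Let $J\ge2$ be an even integer, to be fixed shortly, and let $n=3+3J$. Define $t_i>0$ by $(\kappa t_i^{-s-1})^J=\tau_i$. For a parameter $K\to\infty$, put
$$K_i=\lfloor t_iK\rfloor,\qquad\delta=K^{-2J(s+1)}.$$
For $m\in\mathbb Z^2$, let $\rho(m)\in\mathbb Z^n$ have coordinates $m_1,\ m_2,\ \ell m_1+m_2$, followed by $J$ copies of each of
$$K_1m_1,\qquad K_2m_2,\qquad K_3(m_1-m_2).$$
Define $\pi_K:X\to(\mathbb R/2\pi\mathbb Z)^2$ by $m\cdot\pi_K(x)=\rho(m)\cdot x$.

Solving for $x_1,x_2$ shows that $\pi_K$ is onto and that its kernel $G_K$ is a torus. The annihilator of $G_K$ is $\rho(\mathbb Z^2)$, whose shortest nonzero vector tends to infinity. Thus $G_K$ equidistributes in $X$, and the characters in $\Sigma$ are distinct on $G_K$ for large $K$.

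We work with the system $(G_K,\Sigma)$. Put
$$\Psi_K(k)=Z^{-1}\|Ek\|_s^s,\qquad D_K=\Psi_K-\Psi.$$
Expanding in Fourier series gives
$$D_K(h_\theta)=\sum_{m\ne0}B(m)e^{im\cdot\pi_K(\theta)},\qquad B(m)=\prod_jb(\rho_j(m)).$$
If $m\ne0$, at least two of $m_1,m_2,m_1-m_2$ are nonzero. Hence
$$|B(m)|\le C_J\,\delta\,|m|^{-J(s+1)}.\tag{4.2}$$
If all three are nonzero, then $B(m)/\delta\to0$. Dominated convergence now gives, uniformly in $\theta$,
$$D_K(h_\theta)=\delta\,W_J(\pi_K\theta)+o(\delta),\tag{4.3}$$
where
$$W_J(\psi)=\sum_{a\ne0}\frac{\tau_1\tau_3b(a)b(\ell a)e^{ia\psi_1}+\tau_2\tau_3b(a)^2e^{ia\psi_2}+\tau_1\tau_2b(a)^2b((\ell+1)a)e^{ia(\psi_1+\psi_2)}}{|a|^{2J(s+1)}}.$$

As $J\to\infty$, the real even functions $W_J$ converge uniformly to
$$\cos\psi_1+\cos\psi_2-\frac{\cos(\psi_1+\psi_2)}{\sqrt2}=\sqrt2-\frac{|\sqrt2-e^{i\psi_1}-e^{-i\psi_2}|^2}{2\sqrt2}.$$
This function is maximal exactly at $\pm(\pi/4,\pi/4)$.

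Fix $J$ so large that every maximizer of $W=W_J$ has first coordinate within $1/10$ of $\pm\pi/4$. Let $\psi^*$ be a maximizer. Then $-\psi^*$ is also a maximizer, but
$$\text{no two maximizers of $W$ differ by }4\psi^*.\tag{4.4}$$
Indeed, $4\psi_1^*$ is within $0.4$ of $\pi$, whereas the first coordinate of a difference of maximizers is within $0.2$ of $0$ or $\pm\pi/2$.

**Step 3: control away from $\mathcal N$.** By equidistribution and equicontinuity, $D_K\to0$ in $C^2$ on the unit ball.

Next differentiate $D_K$ at $h_\theta$ in the directions $w_Ih_\theta$ and $iw_Ih_\theta$. Since $|\cos\frac x2|^s\tan\frac x2=-\frac2s\frac d{dx}|\cos\frac x2|^s$, we get
$$|\nabla D_K(h_\theta)|\lesssim\sum_{m\ne0}\prod_j(1+|\rho_j(m)|)\,|b(\rho_j(m))|\lesssim\sum_{m\ne0}|B(m)|^{2/3}\lesssim\delta^{2/3}.$$
The second inequality uses $s+1>3$, and the third uses (4.2).

Let $k$ be a unit vector, and let $\zeta h_\theta$ be a nearest point of $\mathcal N$, at distance $\Delta$. Taylor's formula gives $D_K(k)\le D_K(h_\theta)+C\delta^{2/3}\Delta+o(1)\Delta^2$. Together with (4.1) and (4.3), this yields, uniformly in $k$,
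$$\Psi_K(k)\le1+\delta W(\pi_K\theta)-\tfrac c2\Delta^2+o(\delta).\tag{4.5}$$
Consequently $Z^{-1}\|E\|^s=1+\delta\max W+o(\delta)$.

Choose $\theta^*$ with $\pi_K\theta^*=\psi^*$, and put $h=h_{-\theta^*}$ and $u=h_{2\theta^*}$. By (4.3),
$$\|Eh\|_s,\ \|E(uh)\|_s\ge(1-o(\delta))\|E\|.\tag{4.6}$$

**Step 4: the gap for $u^2$.** We claim that, for some $c'>0$ and all large $K$,
$$[u^2]\le(1-c'\delta)\|E\|^2.\tag{4.7}$$
Let $f,g$ attain $[u^2]$, and let $k,k'$ be $E^*f,E^*g$ normalized in $L^2(\nu)$. Since $\|E^*f\|_2=\langle f,Ek\rangle\le\|Ek\|_s$, we have
$$[u^2]\le\|Ek\|_s\,\|Ek'\|_s\,|\langle u^2k,k'\rangle|.$$

If (4.7) fails, then along a subsequence each of the three factors is within a factor $1-o(\delta)$ of its maximum. By (4.5), $k$ and $k'$ are then within $o(\sqrt\delta)$ of points $\zeta h_\theta$ and $\zeta'h_{\theta'}$, and both $W(\pi_K\theta)$ and $W(\pi_K\theta')$ tend to $\max W$.

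The third factor forces $\theta'=\theta+4\theta^*+o(\sqrt\delta)$ in $X$. The map $\pi_K$ has Lipschitz constant $O(K)$, and $K\sqrt\delta\to0$. Hence $\pi_K\theta'-\pi_K\theta\to4\psi^*$. Passing to limit points contradicts (4.4), so (4.7) holds.

Finally take the $\lceil T/\delta\rceil$-th tensor power, where $e^{-c'T}<\varepsilon$. For large $K$, (4.6) and (4.7) give the lemma. ∎

From now on $\mathbb T=\mathbb R/\mathbb Z$, and $\hat F(y)=\sum_\alpha F(\alpha)e(-\alpha\cdot y)$ for $F$ on $\mathbb Z^n$. We write $e_i$ for the standard basis vectors.

**Lemma 4.2.** For every $N\ge2$ and $\varepsilon>0$ there are a probability measure $\nu$ on $\mathbb T$, a number $\lambda>0$, unimodular functions $h,u_1,\dots,u_N$, and finitely supported sequences $g_1,\dots,g_N$ on $\mathbb Z$ with the following properties.

1. $\|\hat f\|_{L^2(\nu)}\le\lambda\|f\|_p$ for all finitely supported $f$.
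2. Suppose $\gamma\in\{-1,0,1\}^N$ is neither $0$ nor of the form $e_i-e_j$, and let $u^\gamma=\prod u_i^{\gamma_i}$. Then for all finitely supported $f,g$,
$$\Big|\int u^\gamma\hat f\,\overline{\hat g}\,d\nu\Big|\le\varepsilon\lambda^2\|f\|_p\|g\|_p .$$
3. $\|\hat g_i-hu_i\|_{L^2(\nu)}\le\varepsilon$ and $\|g_i\|_p\le C_p/\lambda$.

*Proof.* Apply Lemma 4.1 with a sufficiently small parameter $\varepsilon'$. Take a product of copies of that system: one copy $(h_{ij},u_{ij})$ for each unordered pair $\{i,j\}$, and one further copy $(h_*,u_*)$. Put
$$u_i=u_*^2\prod_{j\ne i}u_{ij},\qquad h=\bar u_*^2\,h_*\prod_{\{i,j\}}h_{ij}.$$
Each $hu_i$ is a tensor product of near-extremizers, so $\|E(hu_i)\|_s/\|E\|$ is as close to $1$ as we wish.

If $\gamma$ is as in (2), then either $\gamma_i=\gamma_j\ne0$ for some $i\ne j$, or $\gamma=\pm e_i$. In both cases one tensor factor of $u^\gamma$ is $u^{\pm2}$. Hence $[u^\gamma]\le\varepsilon'\|E\|^2$.

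All these quantities are determined by the norm $k\mapsto\|Ek\|_s$ on a finite-dimensional space, because $E^*$ maps the unit ball onto the polar of $\{k:\|Ek\|_s\le1\}$. So they change arbitrarily little when the torus is replaced by a well-distributed finite cyclic subgroup $\mathbb Z/P\mathbb Z$. A product of groups of distinct large prime orders will do.

Give this group counting measure and identify $\Sigma$ with a subset of $\{0,\dots,P-1\}$. Let $\lambda$ be the norm of $f\mapsto(\hat f(\sigma/P))_\sigma$ from $\ell^p$ to $L^2(\nu)$. Let $g_i^0$ be the function of norm $1/\lambda$ that is dual to $E(hu_i)$. Then $\|\hat g_i^0\|_2\le1$ and $\langle\hat g_i^0,hu_i\rangle$ is close to $1$. Thus (1)–(3) hold on $\mathbb Z/P\mathbb Z$, with $\varepsilon/2$ in place of $\varepsilon$.

To pass to $\mathbb Z$, spread the mass of each $\sigma$ uniformly over $[\sigma/P,(\sigma+1)/P)$, and extend $h,u_i$ as step functions. For $f$ on $\mathbb Z$ and $0\le\eta<1$,
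$$\hat f\Big(\frac{\sigma+\eta}P\Big)=\hat f_\eta\Big(\frac\sigma P\Big),\qquad f_\eta(x)=\sum_{y\equiv x\bmod P}f(y)e(-y\eta/P).$$
Minkowski's inequality and Parseval's identity give $\int_0^1\|f_\eta\|_p^2\,d\eta\le\|f\|_p^2$. This proves (1) and (2).

The sequence $g_i^0(y\bmod P)\int_0^1e(y\eta/P)\,d\eta$ has $\ell^p$ norm at most $C_p/\lambda$. Its transform is the step-function extension of $\hat g_i^0$. A long enough truncation of it satisfies (3). ∎

## 5. Large partial sums

For a probability measure $\mu$ on $\mathbb T^n$, let $A(\mu)\ge1$ be the best constant in
$$\|\hat F\|_{L^p(\mu)}\le A(\mu)\|F\|_{\ell^p(\mathbb Z^n)}$$
for finitely supported $F$. Let $\Pi_j\hat F$ be the part of $\hat F$ with frequencies in $\mathbb Z^j\times\{0\}$, and put $F^*=\max_{0\le j\le n}|\Pi_j\hat F|$.

**Proposition 5.1.** For every $B$ there are a probability measure $\mu$ on some $\mathbb T^n$ and a finitely supported $f$ with $f(0)=0$ such that
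$$A(\mu)\|f\|_p\le C_p,\qquad\mu\{f^*>B\}\ge\tfrac12 .$$

*Proof.* **The measure.** Fix an integer $D$ with $\log(D/3)>B+1$. Let $N=DL$ with $L$ large, and apply Lemma 4.2 with $\varepsilon=3^{-N}$.

Put $H_{\omega k}=1/(\omega-k)$ for $\omega\ne k$, and $H_{\omega\omega}=0$. For $1\le\omega\le D$ and $1\le i\le N$, let
$$m_i(\omega)=D^{1/p}L^{-1/s}H_{\omega,\lceil i/L\rceil}.$$
Then $|m_i|\le DN^{-1/s}\le\frac12$ for large $L$.

The matrix $H$ is bounded on $\ell^p$ by M. Riesz's theorem. By the Marcinkiewicz–Zygmund theorem it is also bounded on Hilbert-space-valued $\ell^p$. Using Hölder's inequality on each block of $L$ indices, we get, for any vectors $v_i$ in a Hilbert space,
$$\frac1D\sum_\omega\Big\|\sum_im_i(\omega)v_i\Big\|^p\le C_p\sum_i\|v_i\|^p.\tag{5.1}$$

For $(\xi,y)\in\mathbb T\times\mathbb T^N$, put $z_i=u_i(\xi)e(-y_i)$ and define
$$d\mu_\omega=\prod_i\big(1+2m_i(\omega)\operatorname{Re}z_i\big)\,d\nu(\xi)\,dy,\qquad\mu=\frac1D\sum_\omega\mu_\omega .$$
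Under $\mu_\omega$ the variables $\xi,z_1,\dots,z_N$ are independent. They satisfy $\mathbb Ez_i^{\pm1}=m_i(\omega)$ and $\mathbb Ez_i^k=0$ for $|k|\ge2$.

**The function.** Let
$$\hat f(\xi,y)=N^{-1/p}\sum_i\hat g_i(\xi)e(-y_i).$$
Then $f(0)=0$ and $\|f\|_p\le C_p/\lambda$.

Up to an error of at most $N3^{-N}$ in $L^2(\mu_\omega)$, the partial sum over $i\le(\omega-1)L$ equals $h(\xi)$ times $N^{-1/p}\sum_{i\le(\omega-1)L}z_i$. The latter has mean $\sum_{k<\omega}(\omega-k)^{-1}\ge\log\omega$. Its variance is at most $N^{1-2/p}$, which tends to $0$. Considering $\omega>D/3$, we find that $\mu\{f^*>B\}\ge1/2$ for large $L$.

**The restriction estimate.** It remains to prove $A(\mu)\le C_p\lambda$. Let $F=(F_\alpha)_{\alpha\in\mathbb Z^N}$ be finitely supported on $\mathbb Z\times\mathbb Z^N$, with $\|F\|_p=1/\lambda$. Write
$$\hat F=\sum_\alpha z^\alpha v_\alpha(\xi),\qquad v_\alpha=u^{-\alpha}\hat F_\alpha\in L^2(\nu),\qquad x_\alpha=\lambda\|F_\alpha\|_p.$$
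Then $\|v_\alpha\|\le x_\alpha$ and $\sum x_\alpha^2\le\sum x_\alpha^p=1$.

Join $\alpha$ and $\alpha'$ by an edge if $\alpha-\alpha'=e_i-e_j$ for some $i\ne j$. By Lemma 4.2(2), every $\mathcal A\subset\mathbb Z^N$ satisfies
$$\Big\|\sum_{\alpha\in\mathcal A}z^\alpha v_\alpha\Big\|_{L^2(\mu_\omega)}^2\le2+\sum_{i\ne j}m_im_j\sum_{\substack{\alpha,\alpha'\in\mathcal A\\ \alpha-\alpha'=e_i-e_j}}\langle v_\alpha,v_{\alpha'}\rangle.\tag{5.2}$$
Call a set of edges *negligible* if the sum of $x_\alpha x_{\alpha'}$ over it is $o(N^{2/s})$, uniformly in $F$. Such a set contributes $o(1)$ to (5.2) as $L\to\infty$ with $D$ fixed.

Let $\tau=1/30$. Call $\alpha$ *large* if $x_\alpha>N^{-1/p+\tau}$, *small* if $x_\alpha\le N^{-1/p-\tau}$, and *medium* otherwise. By the triangle inequality in $L^2(\mu_\omega)$, we may apply (5.2) to these three sets separately.

*Large vertices.* Their weights $x_\alpha$ sum to at most $N^{1/s-\tau(p-1)}$. So the edges between them are negligible.

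*Small vertices.* Restrict $x$ to these vertices, and let $p<a<2$. By the Hölder, Hausdorff–Young and Khintchine inequalities,
$$\sum_{\text{edges}}x_\alpha x_{\alpha'}\le\int_{\mathbb T^N}|\hat x(y)|^2\Big|\sum_ie(y_i)\Big|^2dy\le C_aN\|x\|_a^2\le C_aN^{1-2(1/p+\tau)(1-p/a)}.$$
As $a\to2$ the exponent tends to $2/s-\tau(2-p)$. So these edges are negligible too.

*Medium vertices.* There are at most $N^{1+2\tau}$ of them, and any $O(N^{2-3\tau})$ edges between them form a negligible set.

A *simplex* is a set of the form $\{\beta+e_i\}_{i\le N}$ or $\{\beta-e_i\}_{i\le N}$. We need two facts.

(a) *A vertex outside a simplex has at most two neighbors in it.* By symmetry, take the simplex $\{e_i\}$. An outside neighbor of $e_i$ has the form $e_i+e_j-e_k$ with $k\ne i,j$. So $i$ is one of its at most two positive coordinates.

(b) *Two distinct vertices either have at most four common neighbors, or have all their common neighbors in two simplices.* Take the vertices $0$ and $\gamma$. A common neighbor $e_a-e_b$ gives $\gamma=e_a-e_b+e_c-e_d$. If nothing cancels, $\gamma$ leaves at most four choices for $(a,b)$. Otherwise $\gamma=e_i-e_j$, and then $a=i$ or $b=j$.

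As long as some simplex contains at least $N^{1/2}$ remaining medium vertices, remove those vertices and call them a *cluster*. There are at most $N^{1/2+2\tau}$ clusters. By (a), every vertex that remains after a cluster is removed has at most two neighbors in that cluster. So at most $2N^{3/2+4\tau}$ edges leave clusters, and they are negligible.

Suppose $n_0\le N^{1+2\tau}$ vertices remain at the end. By (b), any two of them have $O(N^{1/2})$ common neighbors among the remaining vertices. In the remaining graph we therefore have $\sum\deg^2\lesssim n_0^2N^{1/2}$. By Cauchy–Schwarz it has $O(n_0^{3/2}N^{1/4})=O(N^{7/4+3\tau})$ edges, which are again negligible.

Only the edges inside clusters are left. For a cluster $\mathcal K=\{\beta\pm e_i:i\in I\}$, with a fixed sign, their contribution to (5.2) is
$$\sum_{\substack{i,j\in I\\ i\ne j}}m_im_j\langle v_{\beta\pm e_i},v_{\beta\pm e_j}\rangle\le Y_{\mathcal K}(\omega)^2,\qquad Y_{\mathcal K}(\omega)=\Big\|\sum_{i\in I}m_i(\omega)v_{\beta\pm e_i}\Big\|.$$
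For large $L$ we conclude that
$$\|\hat F\|_{L^p(\mu_\omega)}\le\|\hat F\|_{L^2(\mu_\omega)}\le6+\Big(\sum_{\mathcal K}Y_{\mathcal K}(\omega)^p\Big)^{1/p}.$$
Raise this to the power $p$ and average in $\omega$. The clusters are disjoint, so (5.1) gives $\|\hat F\|_{L^p(\mu)}\le C_p$. ∎

## 6. Divergence almost everywhere

To combine infinitely many examples, we first make the restriction constant close to $1$. We identify densities with the measures they define.

**Lemma 6.1.** For every $\varepsilon>0$ there are a continuous probability density $\rho$ on some $\mathbb T^n$ and a finitely supported $f$ with $f(0)=0$ such that
$$A(\rho)\le1+\varepsilon,\qquad\|f\|_p\le\varepsilon,\qquad\rho\{f^*>1/\varepsilon\}>1-\varepsilon .$$

*Proof.* We first show that for each $\eta>0$ there is $c=c(\eta,p)\in(0,1)$ with the following property. If $t=c\,A(\mu)^{-p}$ and $\mu_t=(1-t)\,dy+t\mu$, then
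$$A(\mu_t)^p\le1+\eta t.\tag{6.1}$$

After translation and scaling, a test sequence has the form $F=\delta_0+v$ with $v(0)=0$ and $|v|\le1$. Then
$$\int|\hat F|^p\,dy\le(1+\|v\|_2^2)^{p/2}\le1+\tfrac p2\|v\|_p^p,$$
$$\int|\hat F|^p\,d\mu\le(1+A(\mu)\|v\|_p)^p\le1+\eta+C_\eta A(\mu)^p\|v\|_p^p .$$
Thus (6.1) holds as soon as $C_\eta c\le1-p/2$.

Choose $T$ with $e^{-T/2}<\varepsilon$, and then $\eta$ with $e^{\eta(T+1)}\le1+\varepsilon$. Take $\mu,f$ from Proposition 5.1. Let $\tilde\mu$ be the product of $M=\lceil T/t\rceil$ copies of $\mu_t$. By Fubini's theorem,
$$A(\tilde\mu)^p\le(1+\eta t)^M\le1+\varepsilon.$$

Let $\hat F$ be the sum of $M$ copies of $\hat f$, one in each group of variables. Since $f(0)=0$,
$$\|F\|_p^p=M\|f\|_p^p\le(T+1)C_p^p/c,$$
and this bound is independent of $B$.

Every partial sum of one copy is a difference of two partial sums of $\hat F$. Hence
$$\tilde\mu\{F^*>B/2\}\ge1-(1-t/2)^M>1-\varepsilon .$$
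Rescale $F$ to have norm $\varepsilon$, and take $B$ large.

Finally convolve $\tilde\mu$ with a continuous approximate identity. This does not increase $A$, because $A$ is translation invariant and $A^p$ is convex. For a close enough approximation, the strict lower bound on the measure of the open set $\{F^*>1/\varepsilon\}$ is preserved. ∎

**Lemma 6.2.** Let $\rho$ be a continuous probability density on $\mathbb T^{n+1}$. For large integers $Q$, let $\rho_Q$ be the probability density on $\mathbb T$ proportional to $\rho(\eta,Q\eta,\dots,Q^n\eta)$. Then $\limsup_{Q\to\infty}A(\rho_Q)\le A(\rho)$.

*Proof.* The curves $\Phi_Q(\eta)=(\eta,Q\eta,\dots,Q^n\eta)$ equidistribute, so the normalizing factors tend to $1$.

Let $\|F_Q\|_p\le1$. The coefficients of size at most $\theta$ have $\ell^2$ norm at most $\theta^{1-p/2}$. They contribute $O_\rho(\theta^{1-p/2})$ in $L^p(\rho_Q)$. There are at most $\theta^{-p}$ other coefficients. So it suffices to treat sums
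$$\sum_{a=1}^kc_{a,Q}\,e(-\alpha_{a,Q}\eta)$$
with $k$ fixed and distinct frequencies.

Pass to a subsequence along which $c_{a,Q}\to c_a$ and the distributions of $(\Phi_Q(\eta),\alpha_{1,Q}\eta,\dots,\alpha_{k,Q}\eta)$ converge weakly. The Fourier transform of each of these distributions is the indicator of a subgroup, and so is that of the limit. The limit is therefore Haar measure on a closed subgroup $H\subset\mathbb T^{n+1}\times\mathbb T^k$.

The projection $H\to\mathbb T^{n+1}$ is onto; call its kernel $H_0$. The functions $e(-\alpha_{a,Q}\eta)$ correspond to distinct characters $\chi_a$ of $H$. Grouping these by their restrictions to $H_0$ gives
$$\sum_ac_a\chi_a=\sum_b\chi'_b\,\hat G_b(y),\qquad\sum_b\|G_b\|_p^p\le1,$$
where $y\in\mathbb T^{n+1}$ and the characters $\chi_b'$ are distinct on $H_0$.

By orthogonality, the average of $|\sum c_a\chi_a|^p$ over the fiber above $y$ is at most
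$$\Big(\sum_b|\hat G_b(y)|^2\Big)^{p/2}\le\sum_b|\hat G_b(y)|^p.$$
Integrating against $\rho$ gives at most $A(\rho)^p$. ∎

*Proof of Theorem 2.* For a function $P$ on $\mathbb T$, let $\mathsf B_tP(\xi_1)$ be the average of $\eta\mapsto P(\eta_1)$ over the ball $B(\xi,t)\subset\mathbb R^d$. This operator multiplies the frequency $\alpha$ by $\beta(t\alpha)$, where $\beta$ is continuous, $\beta(0)=1$, and $\beta$ vanishes at infinity.

Starting from $w_0=1$, we construct continuous probability densities $w_m$ on $\mathbb T$, trigonometric polynomials $P_m$, and finite sets $T_m\subset(0,1/m)$ such that:

1. $A(w_m)\le(1+2^{-m})A(w_{m-1})$;
2. the coefficients of $P_m$ have $\ell^p$ norm at most $2^{-m}$;
3. $\|\mathsf B_tP_m\|_\infty\le2^{-m}$ for $t\in T_1\cup\dots\cup T_{m-1}$;
4. $w_m(O_l)>1-2^{-l}$ for all $l\le m$, where $O_l$ is the open set
$$O_l=\Big\{\max_{t\in T_l}|\mathsf B_tP_l|>l+1+\sum_{k<l}\|P_k\|_\infty\Big\}.$$

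At step $m$, take $\rho,f$ from Lemma 6.1, with $\varepsilon<2^{-m}$ and $1/\varepsilon>m+2+\sum_{k<m}\|P_k\|_\infty$. Put
$$w_m=(w_{m-1}\otimes\rho)_Q,\qquad P_m(\eta)=\hat f(Q\eta,\dots,Q^n\eta),\qquad T_m=\{Q^{-j-1/2}:0\le j\le n\}.$$
We check the four conditions for large $Q$.

Condition (1) follows from Lemma 6.2 and Fubini's theorem. Condition (2) holds because distinct frequencies of $\hat f$ remain distinct. Condition (3) holds because $f(0)=0$, so all frequencies of $P_m$ tend to infinity.

For (4), note that under $w_m$ the distribution of $(\eta,Q\eta,\dots,Q^n\eta)$ tends weakly to $w_{m-1}\otimes\rho$. This preserves the strict inequalities for $l<m$. It also gives the inequality for $l=m$, because uniformly in $\eta$
$$\mathsf B_{Q^{-j-1/2}}P_m(\eta)-(\Pi_j\hat f)(Q\eta,\dots,Q^n\eta)\to0 .$$

Let $\mu_1$ be a weak limit point of $(w_m)$. Then $A(\mu_1)\le\prod_m(1+2^{-m})<3$ and $\mu_1(\overline{O_m})\ge1-2^{-m}$.

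The series $P=\sum P_m$ converges in $L^2(\mathbb T)$, and $P=\hat c$ for some $c\in\ell^p(\mathbb Z)$. By (3), $\max_{t\in T_m}|\mathsf B_tP|\ge m$ on $\overline{O_m}$. The Borel–Cantelli lemma gives
$$\limsup_{t\to0}|\mathsf B_tP|=\infty\qquad\mu_1\text{-almost everywhere.}\tag{6.2}$$

Let $\mu$ be the product of $\mu_1$ with Lebesgue measure in the other $d-1$ variables, viewed as a measure on $[0,1)^d$. As a measure on $\mathbb T^d$ it has $A(\mu)<3$. For Schwartz $g$,
$$\hat g(\xi)=\int_{[0,1)^d}e(-x\cdot\xi)\sum_{\alpha\in\mathbb Z^d}g(x+\alpha)e(-\alpha\cdot\xi)\,dx.$$
Minkowski's and Hölder's inequalities give $\|\hat g\|_{L^p(\mu)}\le3\|g\|_p$. By density, $\mu$ satisfies $\mathrm R(p,p)$.

Finally choose a Schwartz function $\varphi$ with $\hat\varphi=1$ on $[-1,2]^d$, and put
$$f=\sum_{\alpha\in\mathbb Z}c(\alpha)\,\varphi(\cdot-\alpha e_1)\in L^p(\mathbb R^d).$$
Then $\hat f(\xi)=P(\xi_1)$ almost everywhere on $[-1,2]^d$, and (6.2) is the required divergence. ∎

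## References

[B] C. Bilz, *Large sets without Fourier restriction theorems*, arXiv:2001.10016.

[BK] A. Bulj, V. Kovač, *Multi-parameter maximal Fourier restriction*, arXiv:2208.08111.

[C] P.-H. Chung, *The sharp Fourier extension estimate for the sphere*, arXiv:2611.11060.

[CK] M. Christ, A. Kiselev, *Maximal functions associated to filtrations*, J. Funct. Anal. 179 (2001).

[D] S. W. Drury, *Restrictions of Fourier transforms to curves*, Ann. Inst. Fourier 35 (1985).

[F] M. Fraccaroli, *Uniform Fourier restriction for convex curves*, arXiv:2111.06874.

[J] M. Jesurum, *Maximal operators and Fourier restriction on the moment curve*, arXiv:2102.09025.

[K] V. Kovač, *Fourier restriction implies maximal and variational Fourier restriction*, arXiv:1811.05462.

[MRW] D. Müller, F. Ricci, J. Wright, *A maximal restriction theorem and Lebesgue points of functions in $\mathcal F(L^p)$*, Rev. Mat. Iberoam. 35 (2019).

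[O] OpenAI, *Local smoothing for the Euclidean wave equation*, preprint, 25 October 2026.

[OSTTW] R. Oberlin, A. Seeger, T. Tao, C. Thiele, J. Wright, *A variation norm Carleson theorem*, J. Eur. Math. Soc. 14 (2012).

[R1] J. P. G. Ramos, *Maximal restriction estimates and the maximal function of the Fourier transform*, arXiv:1810.06971.

[R2] J. P. G. Ramos, *Low-dimensional maximal restriction principles for the Fourier transform*, arXiv:1904.10858.

[STW] E. M. Stein, M. Taibleson, G. Weiss, *Weak type estimates for maximal operators on certain $H^p$ classes*, Rend. Circ. Mat. Palermo, Suppl. 1 (1981).

[V] M. Vitturi, *A note on maximal Fourier restriction for spheres in all dimensions*, arXiv:1703.09495.

*Note on [R2].* Section 4.3 of the arXiv version states obstructions for $\mathcal M_r$ on spheres, in dimensions $d\ge3$, that would conflict with Theorem 1. They rest on the lower bound $\mathcal M_r1_T\gtrsim t^{1/r}$ on a fixed portion of the sphere, where $T$ is a tube of radius $t$ about a coordinate axis. Away from the coordinate hyperplanes the correct size is $t^{(d-1)/r}$, so that example gives only $r\le p'$.
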